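\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[colorlinks]{hyperref}
\usepackage[top=2.5cm, left=2cm, right=2cm, bottom=3.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\stable}{stable}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
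\newcommand{\eps}{\varepsilon}

\title{Large lattices in $\SU(4,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the arithmetic subgroups of $\SU(4,1)$ defined by Hermitian forms over the fifth cyclotomic field are large: they have subgroups of finite index with non-abelian free quotients. The corresponding compact ball quotients map holomorphically onto curves of genus at least two. Such maps were previously known only up to dimension three. For congruence subgroups of the first kind, dimension four is the highest possible.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Some history}

A group is \emph{large} if some subgroup of finite index has a non-abelian free quotient. Let $\Gamma$ be a torsion-free cocompact lattice in $\SU(d,1)$, acting on the ball $\B^d$. By theorems of Siu, Beauville and Catanese (see \cite[Chapter 2]{ABCKT}), $\Gamma$ has such a quotient precisely when $\Gamma\backslash\B^d$ maps holomorphically onto a curve of genus at least two. This paper answers the following question.

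\begin{quote}
\textbf{Main question.}
Is there a large lattice in $\SU(d,1)$ for some $d\ge 4$? In particular, can a compact ball quotient of dimension at least four fibre over a curve of genus at least two?
\end{quote}

\paragraph{Real hyperbolic space.}
Lubotzky \cite{Lubotzky} showed that a closed real hyperbolic manifold containing a closed totally geodesic hypersurface has large fundamental group. This gives examples in all dimensions. His method is not available for the ball, which has no totally geodesic real hypersurfaces when $d\ge2$.

\paragraph{Dimensions two and three.}
Livn\'e \cite{Livne} constructed fibred ball quotients of dimension two. Further examples come from the lattices of Deligne and Mostow \cite{DM,Mostow}, whose quotients parametrize weighted points on the line: one forgets all but four of the points. Deraux \cite{Deraux} classified the forgetful maps which are morphisms of orbifolds, and obtained examples in dimensions two and three. Stover \cite{Stover} used them to study the growth of Betti numbers, and noted that no retractions of the kind he needed were known for $d>3$. Koziarz and Mok \cite{KM} proved that a fibration of a compact ball quotient over a curve always has singular fibres. I know of no earlier large lattice with $d\ge 4$.

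\paragraph{Cup products.}
Kazhdan \cite{Kazhdan} used theta series to construct holomorphic $1$-forms on arithmetic ball quotients of every dimension. Hill \cite{Hill} proved that on a suitable congruence cover, the K\"ahler class is a sum of cup products of classes of degree one. His idea is that such products can be identified without computing them. Poincar\'e duality and the Hard Lefschetz Theorem detect them, and the action of the Hecke operators leaves only one candidate. Stover and Toledo \cite{ST} obtained the same result independently, and extended it to totally geodesic divisors. Both papers apply it to residual finiteness of central extensions.

We shall identify cup products in a similar way, but with a divisor of square zero in place of the K\"ahler class. This forces a wedge product of two holomorphic $1$-forms to vanish, and so produces a fibration.

\subsection{Statement of results}

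Let $E$ be a CM field. Let $h$ be a Hermitian form on $E^{d+1}$ which has signature $(d,1)$ at one infinite place and is definite at the others. The arithmetic subgroups of $\SU(h)$ project to lattices in $\SU(d,1)$. We say that these lattices, and all lattices commensurable with them, are of the \emph{first kind over $E$}. They are cocompact when $[E:\Q]>2$. Throughout the paper, $\zeta=e^{2\pi i/5}$.

\begin{theorem}\label{thm:main}
Let $2\le d\le 4$. Every lattice $\Gamma\subset\SU(d,1)$ of the first kind over $\Q(\zeta)$ is large.
\end{theorem}

We prove this in the following stronger form. We write $\sigma$ for the class of the invariant K\"ahler form, scaled to be rational.

\begin{theorem}\label{thm:fibres}
Let $\Gamma$ be as in Theorem~\ref{thm:main}. There exist a torsion-free subgroup $\Gamma'$ of finite index, a curve $C$ of genus at least two, and surjective holomorphic maps $f_1,\dots,f_m:\Gamma'\backslash\B^d\to C$, such that
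\[
\sigma=c_1f_1^*[\mathrm{pt}]+\dots+c_mf_m^*[\mathrm{pt}]\qquad\text{for some } c_i\in\Q .
\]
In particular, $(f_1,\dots,f_m):\Gamma'\backslash\B^d\to C^m$ is a finite map. If $\Gamma$ is a congruence subgroup, then $\Gamma'$ may be chosen to be one as well.
\end{theorem}

Both theorems come from a single lattice. Let $\eps=\frac{1+\sqrt5}2$, and let $\Lambda$ be the unitary group over $\Z[\zeta]$ of the form
\[
x_1\bar x_1+x_2\bar x_2+x_3\bar x_3+x_4\bar x_4-\eps\, x_0\bar x_0 .
\]

\begin{lemma}\label{key}
There is a torsion-free normal congruence subgroup $\Lambda'\subset\Lambda$, consisting of matrices of determinant one, with the following property. On $X=\Lambda'\backslash\B^4$ there are a divisor $D$ and a space $\Omega$ of holomorphic $1$-forms, with $\dim\Omega\ge2$, such that
\[
[D]\cup[D]=0\qquad\text{and}\qquad \phi\cup\bar\phi\in\C\cdot[D]\quad\text{for all }\phi\in\Omega .
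\]
\end{lemma}

We deduce the two theorems from this lemma in Section~\ref{sec:thm}, and prove the lemma in Section~\ref{sec:lemma}. The last section uses a spectral gap to show that the range of dimensions is optimal for congruence subgroups, and to identify the curve.

\begin{theorem}\label{thm:sharp}
Let $d\ge5$. A cocompact congruence subgroup of $\SU(d,1)$ of the first kind, over any CM field, has no non-abelian free quotient.
\end{theorem}

\begin{theorem}\label{thm:curve}
The curve $C$ in Theorem~\ref{thm:fibres} may be taken to be $y^2=x^5-1$. The group $\Lambda$ maps onto the triangle group $\Delta(2,5,10)$.
\end{theorem}

\paragraph{Remarks}
\begin{enumerate}
\item
Theorem~\ref{thm:main} applies to Mostow's cocompact lattice with weights $\frac1{10}(2,3,3,3,3,3,3)$ \cite{Mostow}. Its largeness is not explained by forgetful maps. Any three of these weights have sum less than one, so the corresponding points may collide, and no cross-ratio is everywhere defined.

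\item
For $d=4$ the theorem covers one commensurability class. For $d=3$ it covers infinitely many, distinguished by the determinant of $h$ modulo norms.

\item
It follows that there are towers of compact ball quotients of dimension four whose first Betti numbers grow linearly with the volume.

\item
We do not decide whether large lattices exist for $d\ge5$. Theorem~\ref{thm:sharp} says nothing about non-congruence subgroups.

\item
Theorems~\ref{thm:sharp} and~\ref{thm:curve} use a theorem of Bergeron and Clozel \cite{BC}, which rests on the work of Arthur and Mok on endoscopy. Theorems~\ref{thm:main} and~\ref{thm:fibres} do not use it.

\item
Several techniques are borrowed. The $1$-form in Section~\ref{sec:lemma} is a theta series of Kazhdan's type. Dividing a form by the equation of a hyperplane and then restricting it is the quasi-pullback of \cite{BKPS}. The use of the Hodge index theorem to find fibrations is familiar from \cite{Totaro}. The averaging argument in Section~\ref{sec:thm} is that of \cite{Hill}.
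\end{enumerate}

\section{Background}\label{sec:background}

\subsection{Lattices, mirrors and modular forms}

Put $E=\Q(\zeta)$, $\cO=\Z[\zeta]$ and $\lambda=-\zeta^3=e^{2\pi i/10}$. Let $x\mapsto x'$ be the automorphism of $E$ with $\zeta'=\zeta^2$, so that $\eps'=-1/\eps$. For $1\le d\le4$, let $L_d$ be the free $\cO$-module on $e_0,\dots,e_d$ with the unimodular form
\[
h(x,y)=x_1\bar y_1+\dots+x_d\bar y_d-\eps\,x_0\bar y_0 .
\]
This form has signature $(d,1)$, and its conjugate $h'$ is positive definite. Let $\Lambda_d=\U(L_d)$. Thus $\Lambda_1\subset\dots\subset\Lambda_4=\Lambda$.

The group $\Lambda_d$ acts cocompactly on the unit ball $\B^d$, whose coordinates are $t_j=x_j/(\sqrt\eps\,x_0)$. We write $g\in\U(d,1)$ in the coordinates $(x_1,\dots,x_d,\sqrt\eps\,x_0)$, and define $j(g,t)$ by
\begin{equation}\label{eq:j}
g(t,1)=j(g,t)\cdot(gt,1).
\end{equation}
We then have $1-|gt|^2=(1-|t|^2)/|j(g,t)|^2$. The ball carries the invariant metric of holomorphic sectional curvature $-1$, with K\"ahler form $\kappa$.

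We identify $\B^{d-1}$ with the hyperplane $H_d=\{t_d=0\}$ of $\B^d$. The $\Lambda_d$-translates of $H_d$ are called \emph{mirrors}. They form a locally finite family, which contains all the coordinate hyperplanes. Their union is a reduced divisor $M_d$. Let $r\in\Lambda_1$ be the complex reflection which multiplies $e_1$ by $\lambda$.

A \emph{form of weight $k$} on $\Lambda_d$ is a holomorphic function $f$ on $\B^d$ such that
\[
f(\gamma t)=\chi(\gamma)\,j(\gamma,t)^kf(t)\qquad(\gamma\in\Lambda_d)
\]
for some character $\chi$ of finite order. If $k>0$, then $f$ is a section of an ample line bundle on a smooth compact quotient of $\B^d$.

\subsection{Stable cohomology}

Let $\G$ be the special unitary group of $L_4\otimes\Q$, regarded as a group over $\Q$. Let $H^\bullet_{\stable}$ be the direct limit of $H^\bullet(\Gamma,\C)$ over the congruence subgroups $\Gamma$ of $\G(\Q)$. The transition maps are injective. We need the following consequences of Matsushima's formula and strong approximation; see \cite{BW} and \cite[\S2.2]{Hill}.

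The action of $\G(\Q)$ on $H^\bullet_{\stable}$ extends to a smooth semi-simple representation of $\G(\A_f)$, compatible with cup products. The subgroup $\G(\Q)$ is dense in $\G(\A_f)$. The invariants in degree two are the multiples of $\sigma$, and $H^8_{\stable}=\C\sigma^4$.

\subsection{Theta functions and the Weil representation}\label{sec:weil}

Give $\C^n$ its standard Hermitian form $(z,v)=\sum z_j\bar v_j$, and let $A$ be the imaginary part. The Fock space consists of the entire functions of finite norm for
\[
\langle f,g\rangle=\int_{\C^n} f\,\bar g\,e^{-\pi|z|^2}.
\]
The monomials are orthogonal, and $\|z^\mu\|^2=\mu!/\pi^{|\mu|}$. Let $\cS$ (respectively $\cS'$) be the space of entire $f$ for which $fe^{-\pi|z|^2/2}$ decays rapidly (respectively grows at most polynomially). The same integral pairs $\cS'$ with $\cS$. For $v\in\C^n$ define
\[
T_vf(z)=e^{\pi(z,v)-\pi|v|^2/2}f(z-v).
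\]
We use three standard facts.

\begin{enumerate}
\item[(a)]
For $g\in\Sp(A)$ there is a unitary operator $U_g$, unique up to a scalar, with $U_gT_vU_g^{-1}=T_{gv}$. It acts on $\cS$ and $\cS'$, preserving the pairing \cite[Chapter 4]{Folland}.

\item[(b)]
Let $L\subset\C^n$ be a lattice on which $A$ is integral and unimodular. Let $\alpha:L\to\{\pm1\}$ be a \emph{semicharacter}, meaning that $\alpha(v+w)=(-1)^{A(v,w)}\alpha(v)\alpha(w)$. Up to a scalar, there is exactly one non-zero entire function $\theta$ with $T_v\theta=\alpha(v)\theta$ for all $v\in L$. It lies in $\cS'$, and its divisor defines the principal polarization of $\C^n/L$ \cite[Chapter 3]{BL}.

\item[(c)]
Suppose that $L=L_4$ and $A=\Tr_{E/\Q}(h/\delta)$, with $\delta\in E$ purely imaginary. On $\G(\R)=\SU(4,1)\times\SU(5)$, the operators $U_g$ can be chosen to form a continuous representation. For this choice, $\theta$ is fixed by a congruence subgroup. Indeed, $\theta$ is a theta distribution with rational characteristics, and the metaplectic cover splits over $\G(\A)$ compatibly with its splitting over $\G(\Q)$. See \cite[Chapter VIII]{BW} and \cite[Proposition 3.1.1]{GR}.
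\end{enumerate}

Suppose that $L$ in (b) is an $\cO$-module and that $\zeta$ preserves $A$. Then there is a \emph{unique $\zeta$-invariant semicharacter}. One exists because the number of semicharacters is a power of two. The ratio of two invariant semicharacters is a homomorphism which is trivial on $(1-\zeta)L+2L=L$.

\section{Example: rank one and rank two over $\Z[\zeta]$}\label{sec:example}

This section contains two calculations in low dimension. The number three appears in each of them, once as an order of vanishing and once as a weight. This coincidence is what singles out $d=4$.

\begin{lemma}\label{lem:genus2}
Let $L\subset\C^2$ be a lattice on which $A$ is integral and unimodular, and which is preserved by $\eta(a,b)=(\zeta a,\zeta^2b)$. Let $\theta$ be the theta function of the $\eta$-invariant semicharacter. Then there are non-zero constants $c_1,c_3$ such that
\[
\theta(a,0)=c_1a+O(a^2),\qquad \theta(0,b)=c_3b^3+O(b^4).
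\]
\end{lemma}

\begin{proof}
The divisor $\Theta$ of $\theta$ in $J=\C^2/L$ is preserved by $\eta$ and by $-1$. It is either a smooth curve of genus two with Jacobian $J$, or the union of two elliptic curves crossing at one point \cite[Corollary 11.8.2]{BL}. In the second case, $\eta$ would preserve both curves and fix their common point. Having order five, it would act trivially on both, which is absurd. So $\Theta$ is smooth, and $da,db$ restrict to a basis of its holomorphic differentials.

The involution $-1$ negates these differentials, so it is the hyperelliptic involution. Its six fixed points lie in $J[2]$, and $\eta$ must fix one of them. The only point of $J[2]$ fixed by $\eta$ is $0$. Hence $0$ is a Weierstrass point of $\Theta$.

The differentials vanishing at $0$ form an $\eta$-stable line. Therefore one of $da,db$ is non-zero at $0$, and the other has a double zero. If $\eta$ acts on the cotangent line at $0$ by $\mu$, then the eigenvalues of these two differentials are $\mu$ and $\mu^3$ respectively. As $\{\mu,\mu^3\}=\{\zeta,\zeta^2\}$, we must have $\mu=\zeta^2$. Thus near $0$ the curve $\Theta$ is a graph $a=p(b)$, where $p$ has a zero of order exactly three. Finally, $\theta$ is a unit times $a-p(b)$.
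\end{proof}

\begin{lemma}\label{lem:triangle}
Let $f$ be a non-zero form of weight $3$ on $\Lambda_1$ with $f(0)=0$. Then $\Div f=M_1$.
\end{lemma}

\begin{proof}
The vector $v=\eps e_1+e_0$ has $h(v,v)=\eps^2-\eps=1$. Therefore $\Lambda_1$ contains the reflection
\[
r_v(x)=x+(\lambda-1)h(x,v)v .
\]
On the disc, $r$ and $r_v$ are rotations through $2\pi/10$ about the points $e_1^\perp=0$ and $v^\perp$. The distance $\ell$ between these points satisfies
\[
\cosh(\ell/2)=|h(v,e_1)|=\eps=\frac{\cos(\pi/3)}{\sin(\pi/10)} .
\]
They are therefore adjacent vertices of the tiling by equilateral triangles with ten at each vertex. The product $rr_v$ is a rotation of order three about the centre of a tile containing both points. Hence $r$ and $r_v$ generate the triangle group $\Delta=\Delta(2,3,10)$, whose covolume is $2\pi/15$.

By the valence formula, a non-zero form of weight $k$ satisfies
\[
\sum_{p\in\Delta\backslash\B^1}\frac{\operatorname{ord}_pf}{|\Delta_p|}=\frac{k}{4\pi}\cdot\frac{2\pi}{15}=\frac k{30}.
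\]
For $k=3$ the right hand side is $\frac1{10}$, and the point $0$ already contributes at least this much. So the zeros of $f$ are simple, and they form the orbit $\Delta\cdot0$. Since $\Div f$ is $\Lambda_1$-invariant, this orbit is $M_1$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:fibres}}\label{sec:thm}

In this section we take Lemma~\ref{key} for granted.

\begin{proof}[Proof of Theorem~\ref{thm:fibres}]
Choose linearly independent $\phi,\psi\in\Omega$. By Lemma~\ref{key}, the class $\phi\cup\bar\phi\cup\psi\cup\bar\psi$ is a multiple of $[D]\cup[D]=0$. Consequently
\[
\int_X\phi\wedge\psi\wedge\bar\phi\wedge\bar\psi\wedge\kappa^2=0 .
\]
The integrand is a positive multiple of $|\phi\wedge\psi|^2\kappa^4$, so $\phi\wedge\psi=0$. The Castelnuovo--de Franchis theorem \cite{Catanese} now gives a surjective holomorphic map with connected fibres
\begin{equation}\label{eq:pencil}
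f:X\to C ,
\end{equation}
where $C$ has genus at least two, and $\phi,\psi$ are pulled back from $C$.

Let $\Phi=f^*[\mathrm{pt}]$, and let $W\subset H^2_{\stable}$ be the span of its $\G(\Q)$-translates. By smoothness and density, $W$ is a $\G(\A_f)$-submodule. Cup product with $\sigma^3$ is an equivariant map from $W$ to the trivial module $H^8_{\stable}$. It is non-zero, because a fibre of $f$ has positive volume. By semi-simplicity, $W$ contains a non-zero invariant vector. Hence $\sigma\in W$, and we may write
\begin{equation}\label{eq:average}
\sigma=\sum_{i=1}^m c_i\cdot g_i\Phi,\qquad g_i\in\G(\Q).
\end{equation}
All the classes here are rational, so we may take $c_i\in\Q$. Let $\Lambda''=\bigcap g_i\Lambda'g_i^{-1}$. On $\Lambda''\backslash\B^4$ we have $g_i\Phi=f_i^*[\mathrm{pt}]$, where $f_i=f\circ g_i^{-1}$, and \eqref{eq:average} holds in the cohomology of this manifold.

Now let $\Gamma$ be defined by a Hermitian space $V$ of dimension $d+1\le5$ over $E$. After applying an automorphism of $E$ and rescaling, we may suppose that $V$ has signatures $(d,1)$ and $(d+1,0)$ at the same places as $L_d$. Then $a=-\eps/\det V$ is totally positive. If $d=4$, we multiply the form by $a$. If $d<4$, we add the diagonal form $\langle1,\dots,1,a\rangle$ of rank $4-d$. The result has the same rank and signatures as $L_4\otimes\Q$, and the same determinant modulo norms. By Landherr's theorem \cite[Chapter 10]{Scharlau}, the two spaces are isometric. This embeds $\SU(V)$ in $\G$.

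Put $\Gamma'=\Gamma\cap\Lambda''$. This has finite index in $\Gamma$, and is a congruence subgroup if $\Gamma$ is. Pull back \eqref{eq:average} along the totally geodesic immersion $\Gamma'\backslash\B^d\to\Lambda''\backslash\B^4$. Any $f_i$ which becomes constant contributes zero, and we discard it. This gives the required formula for $\sigma$. Since $\sigma$ has positive degree on every curve, no curve is contracted by all the $f_i$. Their product is therefore a finite map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\sigma\ne0$, there is at least one surjective map $f_i:\Gamma'\backslash\B^d\to C$. The image of $\Gamma'$ in $\pi_1(C)$ has finite index. It is therefore a surface group of genus at least two, and has a non-abelian free quotient.
\end{proof}

\section{Proof of Lemma~\ref{key}}\label{sec:lemma}

We construct a holomorphic $1$-form $ds$, and show that the level sets of $s$ through the mirrors consist of nothing but mirrors. The cup products are then determined by the Hodge index theorem.

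\subsection{A holomorphic $1$-form}

\begin{proposition}\label{prop:s}
There are a holomorphic function $s$ on $\B^4$ and a character $\chi$ of $\Lambda$, trivial on a congruence subgroup of $\Lambda\cap\G(\Q)$, such that:
\begin{enumerate}
\item $\gamma^*ds=\chi(\gamma)\,ds$ for all $\gamma\in\Lambda$;
\item $s=t_1t_2t_3t_4\cdot q(t)$, where $q$ is holomorphic and $q(0)\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The theta function.}
The element $\delta=\eps\sqrt5\,(\zeta-\zeta^{-1})$ generates the different of $E$. Hence the alternating form $A=\Tr_{E/\Q}(h/\delta)$ is integral and unimodular on $L_4$. Both $\delta$ and $\delta'$ are positive multiples of $i$.

Write $L_4\otimes\R=V_1\oplus V_2$ using the map $x\mapsto(x,x')$. Choose coordinates $u_j$ on $V_1$ and $y_j$ on $V_2$, which are positive multiples of $x_j$ and $x_j'$, so that $A$ is the imaginary part of the Hermitian form
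\[
|u_1|^2+\dots+|u_4|^2-|u_0|^2+|y_0|^2+\dots+|y_4|^2 .
\]
Then $t_j=u_j/u_0$. Put $z_j=u_j$ for $j\ge1$, and $z_0=\bar u_0$. The coordinates $(z,y)$ identify $L_4\otimes\R$ with $\C^{10}$ as in Section~\ref{sec:weil}.

Let $\alpha$ be the $\zeta$-invariant semicharacter of $L_4$, and let $\theta$ be its theta function. By uniqueness, $\alpha$ is $\Lambda$-invariant. By (a) and (b), $\theta$ is therefore an eigenvector of $U_\gamma$ for every $\gamma\in\Lambda$.

Again by uniqueness, $\theta$ is the product of the theta functions of the five summands $\cO e_j$. For $j\ge1$, the scalar $\zeta$ acts on $(z_j,y_j)$ by $(\zeta,\zeta^2)$. On the remaining summand, the scalar $\zeta^3$ acts on $(y_0,z_0)$ by $(\zeta,\zeta^2)$. Lemma~\ref{lem:genus2} thus gives
\begin{equation}\label{eq:leading}
\theta(z,0)=z_1z_2z_3z_4\,z_0^3\cdot p(z),\qquad p\text{ entire},\quad p(0)\ne0 .
\end{equation}

\emph{Vectors attached to points of the ball.}
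For $u\in V_1$, the derivative of $T_{cu}$ in the real variable $c$ at $c=0$ is $P(u)+Q(u)$, where
\[
P(u)=\pi u_0z_0-\sum_{j=1}^4u_j\frac{\partial}{\partial z_j},\qquad
Q(u)=\pi\sum_{j=1}^4\bar u_jz_j-\bar u_0\frac{\partial}{\partial z_0}.
\]
These are its linear and antilinear parts as a function of $u$. Let $g\in\U(V_1)\times\U(V_2)$. Conjugation by $U_g$ takes $P(u)$ to $P(gu)$ and $Q(u)$ to $Q(gu)$. For the same reason, it preserves the span of the operators $\partial/\partial y_j$.

For $t\in\B^4$, define
\[
\psi_t=\exp\Big(\pi z_0\sum_{j=1}^4\bar t_jz_j\Big)\in\cS .
\]
Expanding in monomials gives $\|\psi_t\|^2=(1-|t|^2)^{-1}$. Up to a scalar, $\psi_t$ is the only entire function annihilated by $Q(t,1)$, by $P(u)$ for all $u\perp(t,1)$, and by all the $\partial/\partial y_j$. Hence $U_g\psi_t$ is a multiple of $\psi_{gt}$. The multiplier is $\langle U_g\psi_t,1\rangle$, which is antiholomorphic in $t$. Comparing norms shows that its absolute value is $|j(g,t)|^{-1}$. It follows that
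\begin{equation}\label{eq:coherent}
U_g\psi_t=c(g)\,\overline{j(g,t)}^{\,-1}\,\psi_{gt}
\end{equation}
for a constant $c(g)$ of absolute value one. For the representation of $\G(\R)$ in (c), the function $c(g)$ is a continuous character of a connected semi-simple group, so it equals $1$.

\emph{The $1$-form.}
For a tangent vector $\xi\in\C^4$ at $t$, put
\[
\omega_t(\xi)=\langle\theta,\,Q(\xi,0)\psi_t\rangle=\pi\sum_{j=1}^4\xi_j\,\langle\theta,z_j\psi_t\rangle .
\]
This defines a holomorphic $1$-form $\omega$ on $\B^4$. Differentiating \eqref{eq:j} shows that $g(\xi,0)$ is congruent to $j(g,t)\cdot(dg\,\xi,0)$ modulo the line spanned by $(gt,1)$. The operator $Q(gt,1)$ annihilates $\psi_{gt}$, and $Q$ is antilinear. So \eqref{eq:coherent} gives
\[
U_g\,Q(\xi,0)\psi_t=c(g)\,Q(dg\,\xi,0)\psi_{gt}.
\]
Since $\theta$ is an eigenvector of $U_\gamma$, we get $\gamma^*\omega=\chi(\gamma)\omega$ for $\gamma\in\Lambda$, with a constant $\chi(\gamma)$. By (c), this constant is $1$ on a congruence subgroup.

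It remains to expand $\omega$ at the origin. Let $a_{\mu,k}$ be the coefficient of $z_1^{\mu_1}\cdots z_4^{\mu_4}z_0^k$ in $\theta(z,0)$, and let $1_j$ be the $j$-th unit multi-index. By orthogonality of monomials,
\[
\pi\langle\theta,z_j\psi_t\rangle=\sum_\beta(\beta_j+1)\,|\beta|!\;\pi^{-|\beta|}\,a_{\beta+1_j,\,|\beta|}\;t^\beta .
\]
Therefore $\omega=ds$, where $s$ has the Taylor series
\[
s(t)=\sum_{\mu\ne0}(|\mu|-1)!\;\pi^{1-|\mu|}\,a_{\mu,\,|\mu|-1}\;t^\mu .
\]
By \eqref{eq:leading}, every term is divisible by $t_1t_2t_3t_4$, and the coefficient of $t_1t_2t_3t_4$ is $6\pi^{-3}p(0)\ne0$. In particular $\omega\ne0$, so $\chi$ is a character.
\end{proof}

Since $r$ fixes the origin, the leading term of $s$ shows that
\begin{equation}\label{eq:chi}
\chi(r)=\lambda .
\end{equation}
Note also that $s\circ\gamma-\chi(\gamma)s$ is constant for each $\gamma\in\Lambda$. As $s$ vanishes on $H_4$, it is constant on every mirror.

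\subsection{The level set through a mirror}

Put $s_4=s$, and define successively
\[
s_{d-1}=(s_d/t_d)\big|_{H_d}\qquad(d=4,3,2).
\]
Thus $s_d$ is the restriction to $\B^d$ of $t_1\cdots t_d\,q(t)$, and it is not identically zero.

Let $d\le3$ and $\gamma\in\Lambda_d$. Then $\gamma$ preserves $H_4$, so $s\circ\gamma=\chi(\gamma)s$. Moreover $\gamma$ replaces $t_k$ by $t_k/j(\gamma,t)$ for each $k>d$. Hence \emph{$s_d$ is a form of weight $4-d$ on $\Lambda_d$}.

\begin{proposition}\label{prop:divisor}
For $d=1,2,3$ we have $\Div s_d=M_d$. The divisors $\Div s$ and $M_4$ agree on a neighbourhood of $H_4$.
\end{proposition}

\begin{proof}
The case $d=1$ is Lemma~\ref{lem:triangle}. Let $2\le d\le4$, and assume that $\Div s_{d-1}=M_{d-1}$.

The function $s_d$ vanishes on every mirror which meets $H_d$. For $d\le3$ this holds because its divisor is $\Lambda_d$-invariant. For $d=4$ it holds because $s$ is constant on each mirror. Remove from $\B^d$ the mirrors which do not meet $H_d$. On the remaining open set we have
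\[
\Div s_d=M_d+R,\qquad R\ge0 .
\]
The divisor $R$ does not contain $H_d$, since $s_{d-1}\ne0$. Restricting the divisor of $s_d/t_d$ to $H_d$ gives
\[
M_{d-1}=(M_d-H_d)\big|_{H_d}+R\big|_{H_d}.
\]
Every mirror of $\B^{d-1}$ has the form $\gamma\{t_1=0\}$ with $\gamma\in\Lambda_{d-1}$, so it is cut out by a mirror of $\B^d$. The first term on the right is therefore at least $M_{d-1}$. Consequently $R|_{H_d}=0$, which means that $R$ does not meet $H_d$. For $d=4$ this is the assertion.

For $d=2$ or $3$, the divisor $R=\Div s_d-M_d$ is effective on all of $\B^d$ and is $\Lambda_d$-invariant. It therefore meets no mirror. On a smooth compact quotient of $\B^d$, the divisor of $s_d$ is then the disjoint union of the images of $M_d$ and $R$. But this divisor is ample, because the weight is positive, and an ample divisor in dimension at least two is connected. Hence $R=0$.
\end{proof}

\subsection{The cup products}

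\begin{proof}[Proof of Lemma~\ref{key}]
Let $\Lambda'$ be a torsion-free principal congruence subgroup of $\Lambda\cap\G(\Q)$ on which $\chi$ is trivial. Then $\Lambda$ acts on $X=\Lambda'\backslash\B^4$, and $\omega=ds$ descends to $X$. Let $D$ be the image of $M_4$ in $X$, with its reduced structure.

Let $\iota_k:D_k\to X$ be the normalizations of the components of $D$. Each $D_k$ is a smooth compact quotient of a mirror. For every cohomology class $x$ on $X$ we have
\begin{equation}\label{eq:projection}
[D]\cup x=\sum_k\iota_{k*}\iota_k^*x .
\end{equation}

Let $p$ be a point of $D$. By Proposition~\ref{prop:divisor} and the action of $\Lambda$, the local primitive of $\omega$ which vanishes at $p$ is a local equation for $D$. The same primitive serves at all nearby points of $D$. These distinguished equations trivialize the line bundle of $D$ along $D$. Hence $\iota_k^*[D]=0$ for all $k$, and \eqref{eq:projection} gives
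\[
[D]\cup[D]=0 .
\]

Now define
\[
N=\{x\in H^1(X,\Q):\iota_k^*x=0\text{ for all }k\}.
\]
This is a rational Hodge substructure, and it is stable under $\Lambda$. Let $\Omega$ be its $(1,0)$-part. Since $s$ is constant on mirrors, $\omega\in\Omega$. By \eqref{eq:chi}, the primitive tenth root of unity $\lambda$ is an eigenvalue of $r$ on $N$. The characteristic polynomial of $r$ is rational, so all four conjugates of $\lambda$ are eigenvalues. Hence $\dim N\ge4$ and $\dim\Omega\ge2$.

Finally, let $\phi\in\Omega$, and put $x=i\,\phi\cup\bar\phi\in H^{1,1}(X,\R)$. Clearly $x\cup x=0$, and $x\cup[D]=0$ by \eqref{eq:projection}. So $x$ and $[D]$ span a totally isotropic subspace for the pairing
\[
(x,y)\longmapsto\int_Xx\cup y\cup\sigma^2 .
\]
By the Hodge index theorem, this pairing on $H^{1,1}(X,\R)$ is non-degenerate with exactly one positive direction. Its totally isotropic subspaces therefore have dimension at most one. Since $D$ is effective and non-empty, $[D]\ne0$. Thus $x$ is a multiple of $[D]$.
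\end{proof}

\section{The bound on the dimension, and the curve $C$}\label{sec:gap}

Let $\lambda_1(Y)$ be the smallest positive eigenvalue of the Laplacian on functions on a compact ball quotient $Y$. Recall that the holomorphic sectional curvature is $-1$. We use the following consequence of the description of the spectrum by Bergeron and Clozel \cite{BC}.

\begin{quote}
If $Y$ is the quotient of $\B^d$, with $d\ge4$, by a torsion-free cocompact congruence subgroup of the first kind, then $\lambda_1(Y)\ge d-1$.
\end{quote}

For the metric with sectional curvatures in $[-4,-1]$, this bound reads $d^2-(d-2)^2$. A fibration gives a bound in the other direction. Its proof combines the Schwarz lemma with the test functions of Hersch, as used by Yang and Yau \cite{YY} and by Bourguignon, Li and Yau \cite{BLY}.

\begin{lemma}\label{lem:eigen}
Let $Y$ be a smooth compact quotient of $\B^d$, with $d\ge2$. Suppose that $f:Y\to C$ is a holomorphic surjection onto a curve of genus $g\ge2$. Then $\lambda_1(Y)<4$. If $g\ge3$, then $\lambda_1(Y)<3$.
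\end{lemma}

\begin{proof}
Let $v$ be the volume of a smooth fibre of $f$. For every $2$-form $\beta$ on $C$, integration along the fibres gives
\begin{equation}\label{eq:fubini}
\int_Y\tr_\kappa(f^*\beta)\,d\mathrm{vol}=\int_Yf^*\beta\wedge\frac{\kappa^{d-1}}{(d-1)!}=v\int_C\beta .
\end{equation}

First take $\beta$ to be the hyperbolic area form. As $df$ has complex rank at most one, $\tr_\kappa f^*\beta$ is the square of its operator norm. This is at most $1$ by the Schwarz--Pick lemma. It is not identically $1$, since $f$ is not a submersion \cite[Theorem 1]{KM}. Hence
\[
4\pi(g-1)\,v<\vol Y .
\]

Next, $C$ has a holomorphic map $\rho$ to the unit sphere of degree $k\le(g+3)/2$. The measure $(\rho\circ f)_*\mathrm{vol}$ has no atoms. By Hersch's lemma, we may compose $\rho$ with a M\"obius transformation so that the three coordinates of $\rho\circ f$ have mean zero on $Y$. Their squares add up to $1$. The energy density of the holomorphic map $\rho\circ f$ is twice the trace of the pulled-back area form. Applying \eqref{eq:fubini} again, we obtain
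\[
\lambda_1(Y)\vol Y\le\int_Y|d(\rho\circ f)|^2\,d\mathrm{vol}=8\pi k\,v .
\]
Combining the two inequalities gives $\lambda_1(Y)<2k/(g-1)$. If $g=2$ then $k=2$, and the bound is $4$. If $g\ge3$, it is at most $(g+3)/(g-1)\le3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Suppose that such a group has a non-abelian free quotient. Then so does a torsion-free congruence subgroup of it. The corresponding ball quotient $Y$ maps holomorphically onto a curve of genus at least two. Therefore $d-1\le\lambda_1(Y)<4$, and so $d\le4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
Construct the map $f:X\to C$ of \eqref{eq:pencil} using $\phi=\omega$, so that $\omega=f^*\eta$ for a differential $\eta$ on $C$. Since $\lambda_1(X)\ge3$, Lemma~\ref{lem:eigen} shows that $C$ has genus two.

The general fibres of $f$ are the leaves of the foliation defined by $\omega$, and $\Lambda$ preserves this foliation. Hence $\Lambda$ acts on $C$ compatibly with $f$. By \eqref{eq:chi} we have $r^*\eta=\lambda\eta$, so $r$ acts on $C$ with order ten. The only curve of genus two with such an automorphism is $y^2=x^5-1$. Its automorphism group is cyclic of order ten, and the quotient orbifold has signature $(2,5,10)$ \cite[\S11.7]{BL}.

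Lift $f$ to a map $\B^4\to\B^1$. This map is equivariant for a homomorphism from $\Lambda$ to the group of all lifts of elements of $\Aut(C)$, which is $\Delta(2,5,10)$. The image contains $\pi_1(C)$, because the fibres of $f$ are connected. It maps onto $\Aut(C)$, because $r$ generates that group. The homomorphism is therefore surjective.
\end{proof}

\end{document}
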